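\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\D}{{\rm d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\corr}{\mathrm{cor}}
\newcommand{\ttC}{\mathsf C}

\begin{document}

\title{A short proof of the vanishing viscosity limit\\ for axisymmetric vortex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gallay and \v{S}ver\'ak proved that, at high Reynolds number, a circular vortex
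filament evolves for a long time like the solution of the heat equation,
translated at the speed given by the Kelvin-Saffman formula. We give a new proof
which uses neither an approximate solution nor the linearized equation. The
logarithmic Sobolev inequality shows that the $L^p$ norms of the vorticity are
essentially no larger than those of a Gaussian. For $p=2$ this limits the loss
of kinetic energy, whereas the bounds for $1<p<2$ imply that any departure from
the Gaussian shape would cost energy. The position of the ring is then obtained
from a single moment of the vorticity. The argument controls the shape of the
ring up to a fixed fraction of the diffusion time, uniformly in the Reynolds
number.
\end{abstract}

\section{Introduction and main result}\label{sec1}

This paper deals with the three-dimensional vorticity equation
\begin{equation}\label{CP}
  \partial_t\omega + u\cdot\nabla\omega - \omega\cdot\nabla u \,=\, \nu\Delta\omega
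  \quad\hbox{in }\R^3\times(0,\infty)\,,\qquad \omega|_{t=0} \,=\, \Gamma\delta_\ttC\,,
\end{equation}
in which $\nu>0$ is the viscosity and $u$ is recovered from $\omega$ by the
Biot-Savart law. The initial datum is a filament of circulation $\Gamma>0$
carried by the circle $\ttC=\{(r_0\cos\vartheta,r_0\sin\vartheta,0)\}$, oriented
by increasing $\vartheta$. Any oriented circle has this form in suitable
coordinates. Problem \eqref{CP} has a global axisymmetric solution without swirl
\cite{FS}, which is unique in a natural class \cite{GS2}.

Diffusion turns the filament into a ring of thickness $\sqrt{\nu t}$, and it has
been known since Helmholtz and Kelvin that a thin ring propels itself along its
axis, see \cite[\S\S161--163]{Lam}. For a Gaussian core, Saffman \cite{Sa}
computed the speed
\begin{equation}\label{KS}
  V(t) \,=\, \frac{\Gamma}{4\pi r_0}\Bigl(\log\frac{8r_0}{\sqrt{\nu t}}
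  -\frac32\log 2-\frac12(1-\gamma_E)\Bigr)\,,
\end{equation}
where $\gamma_E$ is Euler's constant. This prediction was justified by Gallay
and \v{S}ver\'ak \cite[Theorem~1.1]{GS4}. To state their theorem, set
$\Rey=\Gamma/\nu$, $T_\adv=r_0^2/\Gamma$, and $\omega_\lin(\cdot,t)=
e^{\nu t\Delta}(\Gamma\delta_\ttC)$. Let $\|\eta\|=\|\eta/r\|_{L^1(\R^3)}$, where
$r$ is the distance to the axis.

\begin{thm}\label{main1}
For each $\sigma\in(0,\frac13)$ there are constants $K,R_0>0$ with the following
property. Whenever $\Gamma,r_0,\nu>0$ and $\Rey\ge R_0$, the axisymmetric
solution of \eqref{CP} satisfies
\begin{equation}\label{mainest}
  \omega(x,t) \,=\, \omega_\lin(x-a(t)e_3,t)+\omega_\corr(x,t)\,,\qquad
  \|\omega_\corr(\cdot,t)\| \,\le\, K\,\Gamma\Bigl(\frac{\sqrt{\nu t}}{r_0}\Bigr)^{1-3\sigma},
\end{equation}
for $0<t<T_\adv\Rey^\sigma$, where $a(t)=\int_0^tV(t_1)\dd t_1$.
\end{thm}

In \cite{GS4} this is proved for some small $\sigma>0$. Our purpose is to give a
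much shorter proof, which also covers all $\sigma<\frac13$. We show in fact that,
if $\epsilon=\sqrt{\nu t}/r_0$ is smaller than an absolute constant, then for
every Reynolds number
\begin{equation}\label{strong}
  \inf_{b\in\R}\|\omega(\cdot,t)-\omega_\lin(\cdot-be_3,t)\| \,\le\, K\Gamma\epsilon\,,\qquad
  \|\omega_\corr(\cdot,t)\| \,\le\, K\Gamma\epsilon\Bigl(1+\frac{t}{T_\adv}
  \log\frac1\epsilon\Bigr)\,,
\end{equation}
with an absolute constant $K$. The paper \cite{GS4} also describes the higher
order corrections to the Gaussian profile, in a weighted $L^2$ norm
\cite[Theorem~2.6]{GS4}. That description is neither used nor recovered here.

\subsection{Main ideas of the proof of Theorem~\ref{main1}}

In self-similar variables the advection terms carry the large factor $\Rey$. To
compensate for it, the proof in \cite{GS4} constructs an approximate solution of
fourth order in $\epsilon$, and then runs weighted energy estimates on the
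equation for the difference. We avoid that factor altogether. To control the
shape of the ring, we only follow in time quantities that are \emph{exactly}
conserved by the Euler equations: the energy, the impulse, and the Casimir
functionals.

The mechanism is easiest to explain for a positive vortex in the plane.

\smallskip\noindent
(a) Whatever the divergence-free drift, a solution issued from a Dirac mass has
$L^p$ norms no larger than those of the heat kernel.

\smallskip\noindent
(b) The energy is dissipated at a rate proportional to the squared $L^2$ norm. By (a), it
is therefore \emph{at least} the energy of the Gaussian.

\smallskip\noindent
(c) Under the constraints (a) for $1<p<2$, the Gaussian is a strict local
\emph{maximizer} of the energy, up to translations.

\smallskip\noindent
Together (b) and (c) force the vorticity to be Gaussian. Property (c) holds
because the logarithmic kernel is a superposition of heat kernels, each of which
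maps the Gaussian to a power of itself and is diagonalized by Mehler's formula.

For a ring, curvature introduces errors of order $\epsilon$ in each step. These
are odd in the radial variable and vanish on the Gaussian. If $d$ is the
distance to the Gaussian, we thus find $d^2\lesssim\epsilon d+\epsilon^2$, hence
$d\lesssim\epsilon$. The same comparison determines the energy up to
$\cO(\epsilon^2)$. Finally, the time derivative of a well-chosen moment of the
vorticity equals, up to small errors, an affine function of the energy, and this gives
\eqref{KS}.

\subsection{Comments on earlier work}

Step (a) is due to Carlen and Loss \cite{CL}, who used the method of Gross
\cite{Gr}. One-sided comparisons with the heat kernel were combined with the
evolution law of the second moment in \cite{GW,GGL}, to characterize the
Lamb-Oseen vortex. In our argument the energy takes the place of that moment.
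Step (c) is an instance of Arnold's variational principle \cite{Arn}, which
Benjamin \cite{Ben} applied to rings and which is also central in \cite{GS4}.
The coercivity of the corresponding quadratic form at the Gaussian was first
established in \cite{GS3}. We prove the version we need directly, and we do not
use the second, dissipative quadratic form studied in \cite{GS3,GS4}.

The use of energy and impulse to confine a thin inviscid ring goes back to
Benedetto, Caglioti, and Marchioro \cite{BCM}, see also Guo, Jeong, and Zhao
\cite{GJZ}. Our computation of the speed is a localized form of the
Helmholtz-Lamb identity \cite[\S162]{Lam}, on which Saffman's formal derivation
rests. Nash's method \cite{Na} was applied to $\omega/r$ by Feng and \v{S}ver\'ak
\cite{FS}.

Two recent preprints are related in spirit. Nguyen \cite{Ng} treats interacting
viscous vortices in the plane without asymptotic expansions, by means of relative
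entropy and an adjoint linearized equation. Abe and Woo \cite{AW} derive a
Kelvin-Hicks formula for steady inviscid rings that maximize the energy under
constraints on the impulse and on one $L^p$ norm.

\section{Preliminaries and sketch of the proof}\label{sec2}

We fix here the notation and state the result in the form in which it will be
proved. Steps (a) and (c) are carried out in Section~\ref{sec3}, and the proof is
completed in Section~\ref{sec4}. Two standard calculations are given in
Appendix~\ref{secA}.

\subsection{The equation in cylindrical coordinates}\label{ssec21}

By scaling we may assume that $\Gamma=r_0=1$, so that $T_\adv=1$ and
$\Rey=1/\nu$. From now on $x=(r,z)$ is a point of the half-plane
$\Omega=\{r>0\}$, $\D x=\D r\dd z$, and $\omega$ is the azimuthal component of the
vorticity, extended by zero to $\R^2$. The norm in Theorem~\ref{main1} is then
$2\pi$ times the norm $\|\cdot\|_1$ of $L^1(\D x)$. We set
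\[
  \epsilon=\sqrt{\nu t}\,,\qquad \beta=\log\frac1\epsilon\,,\qquad \zeta=\frac\omega r\,,
  \qquad \cG_y(x)=\frac{1}{4\pi\epsilon^2}\,e^{-|x-y|^2/(4\epsilon^2)}\,,
\]
and we note that $\|\cG_y-\cG_{y'}\|_1\le|y-y'|/\epsilon$. Equation \eqref{CP}
becomes
\begin{equation}\label{omeq}
  \partial_t\omega+\partial_r(u_r\omega)+\partial_z(u_z\omega) \,=\,
  \nu\bigl(\partial_r^2\omega+\partial_z^2\omega+\partial_r\zeta\bigr)\,,\qquad
  (u_r,u_z)=\frac1r(-\partial_z\psi,\partial_r\psi)\,,
\end{equation}
where
\begin{equation}\label{BS}
  \psi(x)=\frac1{2\pi}\int\cK(x,x')\,\omega(x')\dd x'\,,\qquad
  \cK=\sqrt{rr'}\,F(s)\,,\qquad s=\frac{|x-x'|^2}{rr'}\,.
\end{equation}
Here $F(s)=\int_0^\pi(2-2\cos\vartheta+s)^{-1/2}\cos\vartheta\dd\vartheta$ is the
Legendre function $Q_{1/2}(1+s/2)$. With $\tilde F(s)=-2sF'(s)$, we have the
classical estimates (see \cite[\S161]{Lam}, \cite[Section~2]{FS})
\begin{gather}\label{Fexp}
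  F(s)=\Bigl(1+\frac{3s}{16}\Bigr)\log\frac8{\sqrt s}-2+\cO(s)\,,\qquad
  \tilde F(s)=1+\cO(s\log s)\qquad\hbox{as }s\to0\,,\\ \label{Fbd}
  0<F(s)\le\tfrac12\log_+(1/s)+C\,,\qquad|\tilde F(s)|\le C\qquad\hbox{for all }s>0\,.
\end{gather}
The coefficient $\frac3{16}$ can be read off from Legendre's equation
$s(s+4)F''+2(s+2)F'=\frac34F$.

We need the following information at \emph{fixed} viscosity.

\begin{thm}[\cite{GS2}]\label{exist}
For each $\nu>0$, equation \eqref{omeq} has a unique mild solution
$\omega\in C^0((0,\infty),L^1\cap L^\infty)$ that is bounded in $L^1$ and
converges weakly to the Dirac mass at $x_0=(1,0)$ as $t\to0$. It is smooth and
positive in $\Omega$, and there is a constant $C_\nu$ such that, for
$\epsilon\le\frac12$,
\begin{equation}\label{short}
  \|\omega(t)-\cG_{x_0}\|_1\le C_\nu\,\epsilon\beta\,,\qquad
  \omega(x,t)\le C_\nu\,\epsilon^{-2}e^{-|x-x_0|^2/(8\epsilon^2)}\,.
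\end{equation}
All derivatives of the velocity are bounded on $\R^3$, locally uniformly in $t>0$.
\end{thm}

The constant $C_\nu$ will not enter our final estimates. By interpolation,
$\omega$, $\zeta$ and their derivatives have Gaussian decay at positive times,
which justifies the integrations by parts below. Let
$\cE(t)=\iint\cK\,\omega\,\omega'\dd x\dd x'=\|u(t)\|_{L^2(\R^3)}^2$. Here and
below, in expressions involving two points, a prime means evaluation at the
second one. The decay of the circulation, the conservation of the impulse (see
\cite[Lemmas~5.1 and~6.4]{GS1}) and the energy identity read
\begin{equation}\label{laws}
  \int\omega\dd x\le1\,,\qquad\int r^2\omega\dd x=1\,,\qquad
  \dot\cE=-4\pi\nu\int r\omega^2\dd x\,.
\end{equation}
Moreover $\partial_t\zeta+u\cdot\nabla\zeta=\nu(\Delta+\frac2r\partial_r)\zeta$
in $\R^3$. If $\Phi\ge0$ is convex and $\Phi(0)=0$, it follows that
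\begin{equation}\label{cas}
  \frac{\D}{\D t}\int\Phi(\zeta)\,r\dd x \,\le\, -\nu\int\Phi''(\zeta)|\nabla\zeta|^2\,r\dd x\,,
\end{equation}
where the term $-2\nu\int\Phi(\zeta(0,z))\dd z$ has been dropped. Nash's argument
turns \eqref{cas} into the following bound, see Section~\ref{ssecA1}.

\begin{lem}\label{Nash}
There is an absolute constant $C_N$ such that, for all $t>0$ and $\lambda>0$,
\[
  \|\zeta(2t)\|_\infty \,\le\, \lambda+C_N(\nu t)^{-3/2}\int_\Omega
  \bigl(\omega(x,t)-\lambda r\bigr)_+\dd x\,.
\]
\end{lem}

\subsection{Self-similar variables}\label{ssec22}

Let $\Theta_0(t)=\inf_{b\in\R}\|\omega(t)-\cG_{(1,b)}\|_1$, which is continuous
for $t>0$. We use a continuity argument based on the hypothesis
\begin{equation}\label{H}
  \Theta_0(t)\le\epsilon^{1/2}\quad\hbox{and}\quad\epsilon^2\|\zeta(t)\|_\infty\le A
  \qquad\hbox{for all }t\in(0,T)\,.
\end{equation}
\emph{Until the end of Section~\ref{ssec42} we assume that \eqref{H} holds, that
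$t\in(0,T)$, and that $\sqrt{\nu T}\le\epsilon_A$. The small threshold
$\epsilon_A$, the positive constants $C,c$, and those implied by $\cO(\cdot)$
depend only on $A$.}

We define the center $\bar x(t)=(\bar r,\bar z)$ to be any maximum point of
\begin{equation}\label{center}
  y\,\longmapsto\,\int e^{-|x-y|^2/(4\epsilon^2)}\,\omega(x,t)\dd x\,.
\end{equation}
No regularity of $\bar x$ in time will be needed. Choose $x_b=(1,b)$ with
$\|\omega-\cG_{x_b}\|_1\le2\epsilon^{1/2}$. The function \eqref{center} differs
by at most $2\epsilon^{1/2}$ from $\frac12e^{-|y-x_b|^2/(8\epsilon^2)}$, so that
$|\bar x-x_b|\le C\epsilon^{5/4}$. Hence
\begin{equation}\label{rough}
  |\bar r-1|\le\epsilon\,,\qquad\|\omega-\cG_{\bar x}\|_1\le C\epsilon^{1/4}\,.
\end{equation}
The \emph{core} is the disk $D=\{|x-\bar x|\le\ell\}$, where
$\ell=\epsilon^{1/8}$. The circulation and the impulse missing from it are
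\[
  \mu_0=1-\int_D\omega\dd x\,,\qquad\mu_2=1-\int_Dr^2\omega\dd x\,,\qquad
  \hbox{and we set}\quad\mu=\mu_0+\mu_2\,.
\]
By \eqref{laws} we have $\mu_0,\mu_2\ge0$ and
$\int_{\Omega\setminus D}(1+r^2)\omega\dd x\le\mu$.

We write $x=\bar x+\epsilon X$ with $X=(R,Z)$, so that $r=\bar r+\epsilon R$, and
we define
\[
  f(X)=4\pi\epsilon^2\,(\omega\1_D)(x)\,,\qquad G(X)=e^{-|X|^2/4}\,,\qquad h=f-G\,.
\]
All integrals, norms, convolutions and scalar products in the variable $X$ refer
to the \emph{normalized} measure $\D X=\D R\dd Z/(4\pi)$, which is usually
omitted. Thus $\int G=1$, $\int R^2G=2$, $\int f=1-\mu_0$, and $0\le f\le C$. We
split the perturbation $h$ into a part dominated by $G$ and an excess:
\[
  h_1=h\,\1_{\{h\le G/20\}}\,,\qquad h_2=h\,\1_{\{h>G/20\}}\,,\qquad f_1=G+h_1=f-h_2\,.
\]
Then $|h_1|\le G$ and $0\le f_1\le\min(f,2G)$, while $h_2\ge0$ vanishes for
$|X|>\ell/\epsilon$. These parts are measured by
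\[
  d=\int(1+|X|)^2|h_1|\,,\qquad\tau=\int h_2\,.
\]
Every error term in the proof will be bounded by one of the quantities
\begin{equation}\label{Rdef}
  \cR(t)=\epsilon^2+\epsilon d+\mu+\beta^{-2}\tau\,,\qquad
  \cR_*(t)=\sup_{0<t_1\le t}\,(t/t_1)^{1/8}\,\cR(t_1)\,.
\end{equation}
From \eqref{rough}, and the Cauchy-Schwarz inequality in the case of $d$, we get
\begin{equation}\label{apriori}
  \|h\|_1+\tau+\mu+d^2+\cR_*\le C\epsilon^{1/4}\,.
\end{equation}
By definition $\cR(t_1)\le\cR_*(t_1)\le(t_1/t)^{1/8}\cR_*(t)$ for $t_1\le t$. We
often use without comment that positive powers of $\epsilon$ absorb powers of
$\beta$. For instance $\ell\beta\tau\le C\cR$.

\subsection{Control of the moments}\label{ssec23}

Let $L(X)=1+\bigl|\log|X|\bigr|$. Since $\log_+\frac1{\epsilon|X|}\le
3\beta+\log_+\frac{\epsilon^2}{|X|}$, any $w\in L^1\cap L^\infty$ satisfies
\begin{equation}\label{pot}
  \sup_X\int\log_+\frac1{\epsilon|X-X'|}\,|w(X')|\dd X' \,\le\,
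  3\beta\|w\|_1+\epsilon^4\|w\|_\infty\,.
\end{equation}
In particular $L*f\le C\beta$ for $|X|\le\ell/\epsilon$. Using
$0\le ff'-f_1f_1'\le h_2f'+fh_2'$ and $|f_1f_1'-GG'|\le2|h_1|G'+G|h_1'|$, we
deduce that
\begin{equation}\label{replace}
\begin{split}
  \iint L(X-X')\,|ff'-f_1f_1'| \,&\le\, C\beta\tau\,,\\
  \iint(1+|X|+|X'|)\,L(X-X')\,|f_1f_1'-GG'| \,&\le\, Cd\,.
\end{split}
\end{equation}
The next lemma says that curvature only produces errors of size $\cR$.

\begin{lem}\label{mom}
The following estimates hold.\\[1mm]
{\rm i)} $\epsilon\int|X||h|\le C\cR$, and
$\epsilon^2\int(1+|X|)^2|h|+\epsilon^3\int(1+|X|)^3f\le C\cR/\beta$.\\[1mm]
{\rm ii)} $|\bar r-1|+\int(r-1)^2f+\bigl|\int(r-1)f^p\bigr|\le C\cR$ for all
$p\in[1,2]$.\\[1mm]
{\rm iii)} Let $q(r,r')$ be a smooth function near $(1,1)$ with $q(1,1)=0$, and
let $k$ be even with $|k|\le L$. Then
\[
  \Bigl|\iint q(r,r')\,k(X-X')\,ff'\Bigr|\le C\|q\|_{C^2}\cR\,,\qquad
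  \epsilon^2\iint|X-X'|^2L(X-X')\,ff'\le C\cR\,.
\]
\end{lem}

\begin{proof}
The two quantities in i) are bounded by $\epsilon d+\ell\tau$ and by
$C(\epsilon^2d+\epsilon^3+\ell^2\tau)$, respectively. For ii), we integrate the
identity $r^2-1=\bar r^2-1+2\bar r\epsilon R+\epsilon^2R^2$ against $f$:
\[
  \mu_0-\mu_2=(\bar r^2-1)(1-\mu_0)+2\bar r\epsilon\int Rh+\epsilon^2\int R^2f\,.
\]
By i) this gives $|\bar r-1|\le C\cR$, and then $\int(r-1)^2f\le C\cR$. The last
bound in ii) follows because $\int RG^p=0$ and $|f^p-G^p|\le C|h|$.

In iii) we may suppose that $\|q\|_{C^2}\le1$. On $D\times D$ both $|q|$ and
$\epsilon^2|X-X'|^2$ are $\cO(\ell)$, so by \eqref{replace} we can replace $f$ by
$f_1$ at the cost of $C\ell\beta\tau\le C\cR$. As $f_1\le2G$, the second bound is
now clear. For the first one, we write
\[
  q=\epsilon(\alpha R+\alpha'R')+\cO\bigl(\cR+\epsilon^2|X|^2+\epsilon^2|X'|^2\bigr)\,,
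  \qquad(\alpha,\alpha')=\nabla q(1,1)\,.
\]
The remainder contributes $\cO(\cR)$. The linear part has zero integral against
$k\,GG'$, by the symmetry $(X,X')\mapsto(-X,-X')$, so it contributes
$\cO(\epsilon d)$ in view of \eqref{replace}.
\end{proof}

\subsection{Stability estimates}\label{ssec24}

The planar energy that appears in the thin ring limit is
\begin{equation}\label{Qdef}
  \cQ[f]=\iint\Bigl(\log\frac8{|X-X'|}-2\Bigr)ff'\,,\qquad
  c_0:=\cQ[G]=\frac32\log2+\frac{\gamma_E}2-2\,.
\end{equation}
To compute $c_0$, note that under the probability measure $GG'\dd X\dd X'$ the
variable $|X-X'|^2/8$ is exponential with mean one, so its logarithm has mean
$-\gamma_E$. The heart of the proof is the two-sided bound
\begin{equation}\label{squeeze}
  -C\cR_* \,\le\, \cE-\beta-c_0 \,\le\, C\cR_*-c\bigl(d^2+\beta\mu+\beta^{-1}\tau\bigr)\,.
\end{equation}
The negative terms are strong enough to absorb $\cR_*$, so \eqref{squeeze} improves
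on hypothesis \eqref{H}. Moreover, formula \eqref{KS} can be written as
\begin{equation}\label{KS2}
  4\pi\dot a \,=\, \beta+c_0+\tfrac32\,,
\end{equation}
and we shall see that the ring moves essentially at speed $(\cE+\frac32)/(4\pi)$.
This leads to the following statement, which implies \eqref{strong} and
Theorem~\ref{main1}.

\begin{thm}\label{main2}
There are absolute constants $\epsilon_0,K>0$ such that, for all $\nu>0$ and all
$t>0$ with $\epsilon=\sqrt{\nu t}<\epsilon_0$,
\[
  \Theta_0(t)\le K\epsilon\,,\qquad
  \Theta(t):=\|\omega(t)-\cG_{(1,a(t))}\|_1\le K\epsilon\,(1+t\beta)\,.
\]
\end{thm}

\section{Comparison with the Gaussian vortex}\label{sec3}

In this section we always write $p=1+\theta$, where $0<\theta\le1$. Note that
$\int G^p=1/p$.

\subsection{Sharp bounds on the Lebesgue norms}\label{ssec31}

We use the logarithmic Sobolev inequality \cite{Gr}, in the Euclidean form of
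\cite[Theorem~8.14]{LL}. With our normalization of $\D X$, it states that
\begin{equation}\label{LSI}
  \frac4p\int|\nabla w|^2 \,\ge\, \int w^2\log w^2+2n-n\log(pn)\,,\qquad n=\int w^2\,,
\end{equation}
for all nonzero $w\in H^1(\R^2)$. Equality holds when $w^2=G^p$.

\begin{prop}\label{Lp}
For all $\theta\in(0,1]$ we have $\int f^p\le\int G^p+C\theta\,\cR_*$.
\end{prop}

\begin{proof}
Let $g=4\pi\epsilon^2\zeta$, so that $g\le4\pi A$ everywhere and $rg=f$ in $D$.
Integrating over the whole half-plane, we define
\[
  N(p,t)=\int g^p\,r\dd X=(4\pi\nu t)^\theta\int_\Omega\zeta^p\,r\dd x\,.
\]
This is a $C^1$ function of $p>1$ and $t>0$, which does not depend on $\bar x$.
By \eqref{cas},
\begin{equation}\label{Ndot}
  t\partial_tN\le\theta(N-I)\,,\qquad\hbox{where}\quad
  I=\frac4p\int|\nabla_X\,g^{p/2}|^2\,r\dd X\,.
\end{equation}

Fix $\chi\in C_c^\infty(0,\infty)$ such that $\chi(r)^2\le r$, with equality on
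$[\frac12,\frac32]$. We apply \eqref{LSI} to $w=\chi(r)g^{p/2}$. An integration by
parts gives
\[
  \frac4p\int|\nabla w|^2=\frac4p\int\Bigl(\chi^2|\nabla g^{p/2}|^2-
  \epsilon^2\chi\chi''g^p\Bigr)\le I+C\epsilon^2\,.
\]
Next we have
\[
  \int w^2\log w^2=p\,\partial_pN-\int(r-\chi^2)\,g^p\log g^p+\int\chi^2\log(\chi^2)\,g^p\,.
\]
The first integrand on the right vanishes in $D$, and is bounded from above by
$Crg$, so its integral is at most $C\mu$. The second one is $\cO(rg)$ outside $D$,
and in $D$ it equals $r^{-\theta}\log(r)f^p=(r-1)f^p+\cO((r-1)^2f)$. Its integral
is therefore $\cO(\cR)$, by Lemma~\ref{mom}. Finally $n=N+\cO(\mu)$, and
$c\le n\le N\le C$ by \eqref{apriori}. Altogether
\[
  I\ge p\,\partial_pN+2N-N\log(pN)-C\cR\,.
\]
Inserting this into \eqref{Ndot}, we see that $U=p^{-1}\log(pN)$ satisfies the
transport inequality
\begin{equation}\label{transport}
  t\partial_tU+p(p-1)\,\partial_pU\le C(p-1)\,\cR\,.
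\end{equation}

The characteristic $t_1\mapsto p_1$ through $(p,t)$ is given by
$1-1/p_1=(1-1/p)\,t_1/t$, and $0<p_1-1\le\theta t_1/t$ for $0<t_1\le t$. Along it,
the derivative of $U$ with respect to $t_1$ is thus at most $C\theta\cR_*(t)/t$.
Since $N(p_1,t_1)\le(4\pi A)^{p_1-1}$, we also have $\limsup U(p_1,t_1)\le0$ as
$t_1\to0$. Hence $U(p,t)\le C\theta\cR_*$, so that $N\le1/p+C\theta\cR_*$ by
\eqref{apriori}. To conclude, we use $1\le r^{-\theta}+\theta(r-1)$ and
Lemma~\ref{mom}:
\[
  \int f^p\le N+\theta\int(r-1)f^p\le\frac1p+C\theta\,\cR_*\,.\qedhere
\]
\end{proof}

\subsection{A consequence of Mehler's formula}\label{ssec32}

For $0<\theta<1$ we consider the Gaussian kernel
\[
  P_\theta=\frac1{1-\theta}\,G^{\theta/(1-\theta)}\,,\qquad\hbox{which satisfies}\quad
  P_\theta*G=G^\theta\,.
\]

\begin{lem}\label{Mehler}
If $0<\theta<1$ and $|w|\le G$, then
\[
  \frac1\theta\,\langle P_\theta*w,w\rangle \,\le\, \frac2\theta\Bigl(\int G^\theta w\Bigr)^2
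  +\Bigl(1-\frac{1-\theta}9\Bigr)\int G^{\theta-1}w^2+2\,\Bigl|\int XGw\Bigr|^2\,.
\]
\end{lem}

\begin{proof}
Write $w=Gv$, and let $|\cdot|_p$ be the norm of $L^2(G^p\dd X)$, so that
$|v|_p^2=\int G^{\theta-1}w^2$. The function
\[
  G(X)P_\theta(X-X')G(X')=\frac1{1-\theta}\exp\Bigl(-\frac{|X|^2+|X'|^2-2\theta X\cdot X'}
  {4(1-\theta)}\Bigr)
\]
is a Gaussian with correlation $\theta$ whose two marginals equal $G^p$. Let
$v=\sum_{n\ge0}v_n$ be the orthogonal expansion of $v$ in $L^2(G^p\dd X)$ into
Hermite polynomials of degree $n$. Mehler's formula \cite[Chapter~4]{Ja} asserts that
$\langle P_\theta*w,w\rangle=\sum\theta^n|v_n|_p^2$. Therefore
\begin{equation}\label{Meh1}
  \frac1\theta\,\langle P_\theta*w,w\rangle\le\frac1\theta|v_0|_p^2+|v|_p^2
  -(1-\theta)|v-v_1|_p^2\,,\qquad|v_0|_p^2=p\Bigl(\int G^\theta w\Bigr)^2\,.
\end{equation}
Let $\Pi$ be the orthogonal projection onto the span of $R$ and $Z$ in
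$L^2(G^2\dd X)$, and let $j=\int XGw$. Then $|\Pi v|_2=\sqrt2\,|j|$. As $v_1$ is
linear and $G^2\le G^p$, we have
\[
  |v_1|_p=\frac2p\,|v_1|_2\le2\,|\Pi(v_1-v)|_2+2\,|\Pi v|_2\le2\,|v-v_1|_p+2\sqrt2\,|j|\,.
\]
Thus $|v|_p^2=|v-v_1|_p^2+|v_1|_p^2\le9|v-v_1|_p^2+16|j|^2$, and the claim follows
from \eqref{Meh1}.
\end{proof}

\subsection{Maximality of the planar energy}\label{ssec33}

\begin{prop}\label{planar}
We have $\cQ[f]\le c_0+\beta\mu_0-c\,(d^2+\beta^{-1}\tau)+C\cR_*$.
\end{prop}

\begin{proof}
{\bf 1.} {\em Decomposition of the kernel.} Let
$y=\epsilon|X|^2/(4-4\epsilon)$. The substitution $\lambda=\theta|X|^2/(4-4\theta)$
gives
\[
  \Lambda(X):=\int_\epsilon^1P_\theta(X)\,\frac{\D\theta}\theta
  =\int_y^\infty e^{-\lambda}\,\frac{\D\lambda}\lambda
  =-\log y-\gamma_E+\int_0^y\frac{1-e^{-\lambda}}\lambda\dd\lambda\,.
\]
It follows that $0\le\Lambda\le2\log_+\frac1{\epsilon|X|}+C$, and that
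\[
  \log\frac8{|X|}-2=\frac12\Lambda(X)+\Bigl(c_\epsilon-\frac\beta2\Bigr)-\Sigma(X)\,,
  \qquad0\le\Sigma(X)\le\epsilon|X|^2\,,
\]
for some constant $c_\epsilon=\cO(1)$. We evaluate this identity at $X-X'$ and
integrate against $ff'-GG'$. Since $\int f=1-\mu_0$, the constant term
contributes at most $(\beta+C)\mu_0$. Since $ff'-GG'\ge-|h_1|G'-G|h_1'|$, the
term $-\Sigma$ contributes at most $C\epsilon d$. Setting $m_\theta=\int G^\theta h$
and using $P_\theta*G=G^\theta$, we obtain
\begin{equation}\label{pl1}
  \cQ[f]-c_0\le\beta\mu_0+\int_\epsilon^1m_\theta\,\frac{\D\theta}\theta
  +\frac12\langle\Lambda*h,h\rangle+C\cR\,.
\end{equation}

\noindent{\bf 2.} {\em The linear term.} Define
\[
  b_\theta=\int\max(f,G)^{\theta-1}h^2\,,\qquad B=\int_\epsilon^1b_\theta\dd\theta\,.
\]
By Taylor's formula, $f^p-G^p\ge pG^\theta h+\frac12p\theta\max(f,G)^{\theta-1}h^2$.
Proposition~\ref{Lp} thus yields $m_\theta/\theta\le C\cR_*-\frac12b_\theta$. We
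multiply this by $1+m_\theta=1+\cO(\epsilon^{1/4})$ and integrate:
\begin{equation}\label{pl2}
  \int_\epsilon^1\bigl(m_\theta+m_\theta^2\bigr)\frac{\D\theta}\theta\le
  C\cR_*-\bigl(1-C\epsilon^{1/4}\bigr)\frac B2\,.
\end{equation}

\noindent{\bf 3.} {\em The quadratic term.} If $h$ is replaced by $h_1$, the
quantities $\langle\Lambda*h,h\rangle$ and $\int_\epsilon^1m_\theta^2\dd\theta/\theta$
change by at most $C\beta\epsilon^{1/4}\tau\le C\cR$, in view of \eqref{pot} and
\eqref{apriori}. Since $\bar x$ is a critical point of \eqref{center}, we have
$\int XG(X)\,\omega\dd x=0$. As $|X|G\le\epsilon$ outside $D$, this gives
$|\int XGh_1|^2\le(\epsilon+C\tau)^2\le C\cR$.

We now apply Lemma~\ref{Mehler} to $h_1$ and integrate over $\theta\in(\epsilon,1)$.
The function $\tilde b_\theta=\int G^{\theta-1}h_1^2$ is nonincreasing in $\theta$,
and $\tilde b_\theta\le\frac{21}{20}b_\theta$ by the definition of $h_1$. Chebyshev's
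integral inequality therefore gives
\[
  \int_\epsilon^1\Bigl(1-\frac{1-\theta}9\Bigr)\tilde b_\theta\dd\theta\le
  \Bigl(1-\frac{1-\epsilon}{18}\Bigr)\int_\epsilon^1\tilde b_\theta\dd\theta\le
  \frac{19}{20}\cdot\frac{21}{20}\,B\,.
\]
Consequently
\begin{equation}\label{pl3}
  \frac12\langle\Lambda*h,h\rangle\le\int_\epsilon^1m_\theta^2\,\frac{\D\theta}\theta
  +\frac{399}{400}\,\frac B2+C\cR\,.
\end{equation}
From \eqref{pl1}--\eqref{pl3} we conclude that $\cQ[f]\le c_0+\beta\mu_0-cB+C\cR_*$.

\smallskip\noindent{\bf 4.} {\em Lower bound on $B$.} By the Cauchy-Schwarz
inequality, $d^2\le C\tilde b_{1/2}\le C\int_{1/4}^{1/2}\tilde b_\theta\dd\theta\le CB$.
On the set where $h_2>0$ we have $G\le f\le21h$, so the integrand of $b_\theta$ is
at least $h_2f^\theta/21$. Where $f\ge\epsilon^4$ we have
$\int_\epsilon^1f^\theta\dd\theta\ge1/(8\beta)$. The points where $f<\epsilon^4$
contribute at most $\epsilon^2$ to $\tau$, because $h_2$ vanishes for
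$|X|>1/\epsilon$. Hence $\tau\le C\beta B+\epsilon^2$, and the proof is complete.
\end{proof}

\section{Energy estimates and stability proof}\label{sec4}

We now return to the axisymmetric energy $\cE$. We first prove \eqref{squeeze},
then remove hypothesis \eqref{H}, and finally locate the ring.

\subsection{Expansion of the energy}\label{ssec41}

\begin{lem}\label{energy}
Let $\cE_D=\iint_{D\times D}\cK\,\omega\,\omega'\dd x\dd x'$. Then
\[
  \cE_D=\beta\Bigl(1-\frac32\mu_0-\frac12\mu_2\Bigr)+\cQ[f]+\cO(\cR)\,,\qquad
  0\le\cE-\cE_D\le\Bigl(\frac\beta4+C\Bigr)\mu\,.
\]
\end{lem}

\begin{proof}
On $D\times D$, expansion \eqref{Fexp} gives
\begin{equation}\label{Kexp}
\begin{split}
  \cK=\beta\sqrt{rr'}+\frac{3\beta\epsilon^2|X-X'|^2}{16\sqrt{rr'}}
  &+\sqrt{rr'}\Bigl(\log\frac8{|X-X'|}-2+\frac12\log(rr')\Bigr)\\
  &+\cO\bigl(\epsilon^2|X-X'|^2L(X-X')\bigr)\,.
\end{split}
\end{equation}
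We integrate against $ff'$. By Lemma~\ref{mom}\,iii), the last two terms give
$\cQ[f]+\cO(\cR)$. In the second term
$(rr')^{-1/2}=1+\cO(\epsilon(1+|X|+|X'|))$ and $\iint|X-X'|^2GG'=8$, so by
Lemma~\ref{mom}\,i) it gives $\frac32\beta\epsilon^2+\cO(\cR)$. For the first
term, we use $|\bar r-1|\le C\cR$ to write
\[
  \sqrt r=\frac{3+r^2}4-\frac38(r-1)^2+\cO\bigl(|r-1|^3\bigr)
  =\frac{3+r^2}4-\frac38\epsilon^2R^2+\cO\bigl(\ell\cR+\epsilon^3|X|^3\bigr)\,.
\]
Thus $\int\sqrt r\,f=1-\frac34\mu_0-\frac14\mu_2-\frac34\epsilon^2+\cO(\cR/\beta)$.
After squaring and multiplying by $\beta$, the terms in $\beta\epsilon^2$ cancel,
and we obtain the expansion of $\cE_D$.

Next, $0\le\cE-\cE_D\le2\int_{\Omega\setminus D}2\pi\psi\,\omega\dd x$. Fix
$x\in\Omega\setminus D$. By \eqref{Fbd} and \eqref{laws},
\[
  2\pi\psi(x)\le\int\sqrt{rr'}\,\log_+\frac1{|x-x'|}\,\omega(x')\dd x'+C(1+r^2)\,.
\]
The region $|x-x'|\ge\ell/2$ contributes at most $\sqrt r\log(2/\ell)$, because
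$\int\sqrt{r'}\,\omega'\dd x'\le\frac14\int(3+r'^2)\omega'\dd x'\le1$. In the
remaining region we have $|x'-\bar x|\ge\ell/2$ and $r'\le1+r$. There the
vorticity has mass $\cO(\epsilon^{1/4})$ by \eqref{rough}, and
$\epsilon^2\omega\le A(1+r)$ by \eqref{H}, so that \eqref{pot} bounds the
contribution by $C(1+r^2)$. As $\log(1/\ell)=\beta/8$, we find
$2\pi\psi(x)\le(\beta/8+C)(1+r^2)$, which gives the second claim.
\end{proof}

\subsection{Control of the shape}\label{ssec42}

\begin{prop}\label{shape}
Under hypothesis \eqref{H}, we have
\[
  \cR+|\cE-\beta-c_0|\le C\epsilon^2\,,\qquad\|\omega-\cG_{(1,\bar z)}\|_1\le C\epsilon\,.
\]
\end{prop}

\begin{proof}
Lemma~\ref{energy} and Proposition~\ref{planar} give the upper bound in
\eqref{squeeze}, because
\[
  -\tfrac32\mu_0-\tfrac12\mu_2+\mu_0+\tfrac14\mu=-\tfrac14\mu\,.
\]
For the lower bound we use \eqref{laws}, \eqref{H}, Lemma~\ref{mom}\,ii), and
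Proposition~\ref{Lp} with $p=2$:
\[
  -t\dot\cE=4\pi\epsilon^2\int r\omega^2\dd x\le\int f^2+\int(r-1)f^2+4\pi A\mu_2
  \le\frac12+C\cR_*\,.
\]
As $t\dot\beta=-\frac12$, this means that $t\frac{\D}{\D t}(\cE-\beta)\ge-C\cR_*$.
By \eqref{replace} we have $|\cQ[f]-c_0|\le C(d+\beta\tau)$, so
Lemma~\ref{energy} and \eqref{apriori} show that $\cE-\beta\to c_0$ as $t\to0$.
Integrating in time and using $\cR_*(t_1)\le(t_1/t)^{1/8}\cR_*(t)$, we get the
lower bound in \eqref{squeeze}.

Comparing the two sides of \eqref{squeeze}, we find
$d^2+\beta(\mu+\beta^{-2}\tau)\le C\cR_*$. By \eqref{Rdef}, it follows that
\[
  \cR\le\epsilon^2+C\epsilon\,\cR_*^{1/2}+C\beta^{-1}\cR_*\le C\epsilon^2+\tfrac12\cR_*\,.
\]
We write this at time $t_1\le t$, multiply by $(t/t_1)^{1/8}$, and take the
supremum over $t_1$. The result is $\cR_*\le C\epsilon^2+\frac12\cR_*$. Since
$\cR_*$ is finite by \eqref{apriori}, we conclude that $\cR_*\le C\epsilon^2$ and
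$d\le C\epsilon$. The first claim now follows from \eqref{squeeze}, and the second
from $\|\omega-\cG_{(1,\bar z)}\|_1\le d+\tau+\mu+|\bar r-1|/\epsilon$.
\end{proof}

\subsection{The continuity argument}\label{ssec43}

Let $A_0=2(1+C_N)$, which is an absolute constant. Suppose that \eqref{H} holds
for some $A$ and $T$ with $\sqrt{\nu T}\le\epsilon_A$. Since $f\le2+h_2$ and
$r\ge\frac12$ in $D$, Proposition~\ref{shape} gives
\[
  \int_\Omega\bigl(\omega-\epsilon^{-2}r\bigr)_+\dd x\le\mu+\tau\le C\beta^2\epsilon^2\le\epsilon\,,
\]
after reducing $\epsilon_A$ if necessary. Using Proposition~\ref{shape} again, and
Lemma~\ref{Nash} with $\lambda=\epsilon^{-2}$, we obtain
\begin{equation}\label{improved}
  \Theta_0(t)\le\tfrac12\epsilon^{1/2}\quad\hbox{on }(0,T)\,,\qquad
  \epsilon^2\|\zeta(t)\|_\infty\le A_0\quad\hbox{on }(0,2T)\,.
\end{equation}

Now fix $\nu>0$. If $\lambda=2C_\nu\epsilon^{-2}$, then by \eqref{short} the
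function $(\omega-\lambda r)_+$ vanishes for $r\ge\frac12$, and its integral over
$\Omega$ is less than $\epsilon$ when $t$ is small. By Lemma~\ref{Nash} and
\eqref{short}, hypothesis \eqref{H} thus holds with $A=2(2C_\nu+C_N)$ for some
small $T>0$. By \eqref{improved} it then holds with $A=A_0$.

Set $\epsilon_0=\epsilon_{A_0}$, and let $T\le\epsilon_0^2/\nu$ be the largest
time for which \eqref{H} holds with $A=A_0$. In view of \eqref{improved} and the
continuity of $\Theta_0$, we must have $T=\epsilon_0^2/\nu$. Therefore \emph{all
the preceding estimates hold for $\epsilon<\epsilon_0$, with absolute constants.}
In particular $\Theta_0\le C\epsilon$, which is the first assertion of
Theorem~\ref{main2}.

\subsection{Control of the vertical position}\label{ssec44}

\begin{prop}\label{position}
If $\epsilon<\epsilon_0$ and $|\bar z-a|\le\frac12$ on $(0,t]$, then
$|\bar z(t)-a(t)|\le C\epsilon^2(1+t\beta)$.
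\end{prop}

\begin{proof}
Fix $\varphi_0\in C_c^\infty(\Omega)$ such that $\varphi_0=z(3+r^2)/4$ when
$|r-1|\le\frac12$ and $|z|\le1$. Let $\varphi=\varphi_0(r,z-a(t))$ and
$Y(t)=\int\varphi\,\omega\dd x$, so that $Y(0+)=0$. In $D$ we have
$\varphi=(\bar z-a+\epsilon Z)(3+r^2)/4$, and we know that
$\frac14\int(3+r^2)f=1+\cO(\mu)$. As $\cR\le C\epsilon^2$, Lemma~\ref{mom} gives
\begin{equation}\label{Y}
  Y=\bar z-a+\cO(\epsilon^2)\,,\qquad\int\partial_z\varphi\,\omega\dd x=1+\cO(\epsilon^2)\,.
\end{equation}
The function $(\partial_r^2+\partial_z^2-r^{-1}\partial_r)\varphi$ is bounded and
vanishes in $D$. So \eqref{omeq} implies
\begin{equation}\label{Ydot}
  \dot Y=-\dot a+\int\xi\cdot\nabla\psi\;\omega\dd x+\cO\bigl((\beta+\nu)\epsilon^2\bigr)\,,
  \qquad\xi=\frac1r(\partial_z\varphi,-\partial_r\varphi)\,.
\end{equation}
By symmetrization, the integral equals $\frac1{4\pi}\iint S\,\omega\,\omega'\dd x\dd x'$,
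where $S=\xi\cdot\nabla_x\cK+\xi'\cdot\nabla_{x'}\cK$. Differentiating \eqref{BS},
we find
\[
  S=q\,\cK+\sqrt{rr'}\,\tilde F(s)\,(q-\kappa)\,,\qquad
  q=\frac{\xi_r}{2r}+\frac{\xi_r'}{2r'}\,,\qquad
  \kappa=\frac{(\xi-\xi')\cdot(x-x')}{|x-x'|^2}\,.
\]
The functions $q,\kappa,\tilde F$ are bounded, so $|S|\le C(\cK+\sqrt{rr'})$. By
Lemma~\ref{energy}, the complement of $D\times D$ contributes $\cO(\beta\mu)$. In
$D$ we have $\xi=\bigl(\frac{3+r^2}{4r},-\frac{z-a}2\bigr)$, so that on $D\times D$
\[
  q=\frac14+\frac38\Bigl(\frac1{r^2}+\frac1{r'^2}\Bigr)\,,\qquad
  \kappa=-\frac12+\frac34\Bigl(1-\frac1{rr'}\Bigr)\frac{(R-R')^2}{|X-X'|^2}\,.
\]
At $r=r'=1$ we get $q=1$ and $\kappa=-\frac12$, whatever the value of the last
quotient. This is the reason for the weight $3+r^2$. By \eqref{Fexp} and
\eqref{Kexp}, the difference $S-\cK-\frac32$ is therefore a finite sum of terms of
the two kinds estimated in Lemma~\ref{mom}\,iii), with coefficients $\cO(\beta)$.
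Using Lemma~\ref{energy}, Proposition~\ref{shape} and \eqref{KS2}, we arrive at
\[
  \iint S\,\omega\,\omega'\dd x\dd x'=\cE_D+\frac32+\cO(\beta\epsilon^2)
  =\beta+c_0+\frac32+\cO(\beta\epsilon^2)=4\pi\dot a+\cO(\beta\epsilon^2)\,.
\]
Thus $|\dot Y|\le C(\beta+\nu)\epsilon^2$ by \eqref{Ydot}, hence
$|Y|\le C(t\beta+\epsilon^2)\epsilon^2$. The claim follows from \eqref{Y}.
\end{proof}

\subsection{Conclusion of the proof}\label{ssec45}

\begin{proof}[\bf Proof of Theorem~\ref{main2}]
It remains to estimate $\Theta$. This function is continuous, and $\Theta(0+)=0$
by \eqref{short}, because $a(t)=o(\epsilon)$ as $t\to0$ for fixed $\nu$. As long as
$\Theta\le1$, Proposition~\ref{shape} gives
$\|\cG_{(1,\bar z)}-\cG_{(1,a)}\|_1\le1+C\epsilon$, which forces
$|\bar z-a|\le\frac12$ if $\epsilon_0$ is small enough. By
Proposition~\ref{position} we then have
\[
  \Theta\le C\epsilon+|\bar z-a|/\epsilon\le C_1\epsilon(1+t\beta)\,.
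\]
The right-hand side increases with $t$. If $\Theta$ ever reaches the value $1$,
then $\Theta\le2\le2C_1\epsilon(1+t\beta)$ at all later times. The estimate thus
holds in every case, with $K\ge2C_1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main1}]
We check in Section~\ref{ssecA2} that $\|\omega_\lin(t)-\cG_{x_0}\|_1\le C\epsilon$.
Together with Theorem~\ref{main2}, this gives \eqref{strong}. Let
$\sigma\in(0,\frac13)$ and $R_0=\epsilon_0^{-3}$. If $\nu\le1/R_0$ and
$t<\nu^{-\sigma}$, then $\epsilon^2<\nu^{1-\sigma}\le\epsilon_0^2$, and
\[
  t<\nu^{-\sigma}<\epsilon^{-2\sigma/(1-\sigma)}\,.
\]
Since $2\sigma/(1-\sigma)<3\sigma$, we obtain
$\epsilon(1+t\beta)\le C_\sigma\,\epsilon^{1-3\sigma}$, and \eqref{mainest} follows.
\end{proof}

\appendix
\section{Appendix to Sections~\ref{sec2} and~\ref{sec4}}\label{secA}

\subsection{Proof of Lemma~\ref{Nash}}\label{ssecA1}

We follow \cite[Lemma~3.8]{FS}. Regard $w=(\zeta-\lambda)_+$ as a function on
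$\R^3$, and take all norms there. By \eqref{cas} the norms $\|w\|_p$, $p\ge1$, are
nonincreasing in time, and $y=\|w\|_{2p}^{2p}$ satisfies
$\dot y\le-2\nu\|\nabla w^p\|_2^2$. Nash's inequality
$\|v\|_2^{10/3}\le C\|\nabla v\|_2^2\,\|v\|_1^{4/3}$, applied to $v=w^p$, gives
$\dot y\le-c\nu\,y^{5/3}\|w(t_1)\|_p^{-4p/3}$ after any time $t_1$. Hence
\[
  \|w(t_2)\|_{2p}\le\Bigl(\frac C{\nu(t_2-t_1)}\Bigr)^{3/(4p)}\|w(t_1)\|_p\,,
  \qquad t_2>t_1\,,
\]
with an absolute constant $C$. Starting from time $t$, we apply this with $p=2^k$
on consecutive intervals of length $2^{-k-1}t$, for $k=0,1,2,\dots$ Since
$\sum_k\frac34\,2^{-k}=\frac32$ and $\sum_kk2^{-k}<\infty$, we obtain
$\|w(2t)\|_\infty\le C(\nu t)^{-3/2}\|w(t)\|_1$. Finally
$\|w\|_1=2\pi\int_\Omega(\omega-\lambda r)_+\dd x$. \hfill$\Box$

\subsection{The solution of the heat equation}\label{ssecA2}

Integrating the three-dimensional heat kernel along $\ttC$, we find that the
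azimuthal component of $\omega_\lin$ equals $J(r)\,\cG_{x_0}(x)$, where
\[
  J(r)=\frac1{\sqrt{4\pi}\,\epsilon}\int_{-\pi}^\pi
  e^{-r\sin^2(\vartheta/2)/\epsilon^2}\cos\vartheta\dd\vartheta\,.
\]
By Laplace's method $J(r)=r^{-1/2}+\cO(\epsilon^2)$ uniformly for $r\ge\frac12$,
so that $|J-1|\le C(|r-1|+\epsilon^2)$ there. For $0<r<\frac12$ we have
$|J|\le C/\epsilon$, and the mass of $\cG_{x_0}$ in $\{r<\frac12\}$ is
exponentially small. Therefore $\|\omega_\lin-\cG_{x_0}\|_1\le C\epsilon$.
\hfill$\Box$

\end{document}
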